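\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inte}{int}

\title[Jordan curves in the level sets of the Brownian sheet]
{Jordan curves in the level sets of the Brownian sheet and related Gaussian random fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:}
The Brownian sheet $W=\{W(t)\}_{t\in(0,\infty)^2}$ is the centered Gaussian field with covariance
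$(s_1\wedge t_1)(s_2\wedge t_2)$. Kendall (1980) showed that a typical point is by itself a connected
component of its level set. Dalang and Mountford (1996, 2001) proved that a Jordan arc in a level set of
$W$ would have to be nowhere differentiable, and they constructed Jordan curves in the level sets of
additive Brownian motion. Whether the level sets of $W$ contain any arc was left open.

We answer this question affirmatively and describe the components of all level sets simultaneously.
Almost surely, every level set of $W$ contains infinitely many Jordan curves. Each of its compact
components is a point or a Jordan curve, apart from at most one bouquet of Jordan curves, which can occur
at countably many levels only. Each arc in a level set has H\"older parametrizations of all orders below
the reciprocal of its upper box dimension. The same holds for fractional Brownian sheets and L\'evy's
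fractional Brownian motion. With any number of parameters, all components are locally connected. The
proofs rest on a small ball estimate over the excursion sets, obtained by splitting an independent smooth
summand off the field.

\section{Introduction and main results}

The Brownian sheet $W=\{W(t)\}_{t\in(0,\infty)^2}$ is the continuous, centered, self-similar Gaussian
field given by the stochastic integral
\begin{equation}\label{eq W}
W(t)=\int_{[0,t_1]\times[0,t_2]}B(du),
\end{equation}
where $B$ is a white noise on $\R^2$. We are interested in the topology of its level sets. For a
continuous real-valued field $X$ on an open set $D\subset\R^N$ and for $a\in\R$, put
\[
L_a=\{t\in D: X(t)=a\}.
\]
The connected components of $L_a$ are the \emph{contours} at level $a$, and a contour is
\emph{nontrivial} if it has more than one point. The components of $\{X>a\}$ and of $\{X<a\}$ are the
\emph{upward} and \emph{downward bubbles} at level $a$. A \emph{Jordan arc} is a homeomorphic image of
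$[0,1]$, and a \emph{Jordan curve} is a homeomorphic image of the circle.

Much is known about the level sets and bubbles of $W$; see Dalang \cite{Dal03} for a survey. Kendall
\cite{Ken80} proved that the contour through a fixed point is almost surely trivial. Dalang and Walsh
\cite{DW93a,DW93b} described the sheet near certain boundary points of a bubble. Dalang and Mountford
showed that upward and downward bubbles can touch \cite{DM97}, and they computed the Hausdorff dimension
of the boundary of a bubble \cite{DM21}.

Nontrivial contours exist, because $L_a$ separates $\{W>a\}$ from $\{W<a\}$. It is natural to ask whether
they are curves, or at least whether \emph{a level set of the Brownian sheet contains a Jordan arc}; see
\cite{DM96,DM01,Dal03}. Dalang and Mountford \cite{DM96} proved that such an arc must be nowhere
differentiable. In \cite{DM01} they constructed Jordan curves in a fixed level set of additive Brownian
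motion $B_1(t_1)+B_2(t_2)$, which approximates $W$ locally. Their construction relies on the additive
form, and to our knowledge the question has remained open for $W$. It arises equally for L\'evy's
fractional Brownian motion, whose contours are Mandelbrot's model of coastlines \cite{Man75}.

Deterministic results do not decide the matter. For a compactly supported Lipschitz function on the plane,
the nontrivial contours at almost every level are Jordan curves \cite{ABC13}. On the other hand, by a
theorem of Krasinkiewicz and Levin, no level set of a Baire generic continuous function on the
two-dimensional sphere contains an arc; see \cite{BD05}.

In this paper we settle the question for a class of Gaussian fields, and for all levels at once. Throughout,
$N\ge2$, $|t|=\max_i|t_i|$ and $Q(t,r)=\{s:|s-t|\le r\}$. A \emph{box} is a product of $N$ nondegenerate
compact intervals that is contained in $D$. It is \emph{rational} if its vertices are rational. Let
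$X=\{X(t)\}_{t\in D}$ be a continuous Gaussian field, not necessarily centered. For a compact set
$K\subset D$ and a function $h$ on $K$, let $\|h\|_K$ be the infimum of the constants $c\ge0$ such that
\begin{equation}\label{eq norm}
\Big(\sum_{l}u_l\,h(t^l)\Big)^2\le c^2\,\Var\Big(\sum_l u_l\,X(t^l)\Big)
\end{equation}
for all finite families $u_l\in\R$, $t^l\in K$, with $\inf\emptyset=\infty$. This is the norm of the
reproducing kernel Hilbert space $\mathcal H(K)$ of $X|_K$. Our standing assumptions are the following.
\begin{itemize}
\item[(A1)] For some $\alpha\in(0,1)$, $X$ is a.s. locally H\"older continuous of order $\alpha$.
\item[(A2)] For every compact $K\subset D$, $\psi\in C^\infty(\R)$ and $1\le i\le N$, the function
$s\mapsto\psi(s_i)$ belongs to $\mathcal H(K)$.
\end{itemize}
Write $\psi^i_{t,r}(s)=\psi((s_i-t_i)/r)$. By Lemma \ref{lem beta} below, (A2) implies that for each box
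$R$ there is a $\beta>0$ such that
\begin{equation}\label{eq beta}
\big\|\psi^i_{t,r}\big\|_{R\cap Q(t,r)}\le c(\psi,R)\,r^{-\beta}
\end{equation}
for all $\psi\in C_c^\infty(\R)$, $1\le i\le N$, $t\in R$ and $0<r\le1$. This is a form of local
nondeterminism. To obtain sharp exponents we use one more condition.
\begin{itemize}
\item[(A3)] For some $H\in(0,1)$, (A1) holds for every $\alpha<H$, and \eqref{eq beta} holds with
$\beta=H$ for every box.
\end{itemize}
Proposition \ref{prop examples} verifies all three conditions for the centered fields with covariances
\begin{align}
&\prod_{i=1}^N\tfrac12\big(s_i^{2H}+t_i^{2H}-|s_i-t_i|^{2H}\big), && D=(0,\infty)^N,\label{eq fbs}\\
&\tfrac12\big(|s|_2^{2H}+|t|_2^{2H}-|s-t|_2^{2H}\big), && D=\R^N\setminus\{0\},\label{eq fbm}
\end{align}
where $|\cdot|_2$ is the Euclidean norm. These are the fractional Brownian sheet and L\'evy's fractional
Brownian motion. The Brownian sheet \eqref{eq W} is \eqref{eq fbs} with $N=2$ and $H=1/2$.

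Our first theorem describes the contours in the plane. A \emph{bouquet} with base point $p$ is a union of
finitely or countably many Jordan curves through $p$ that are otherwise disjoint and whose diameters tend
to zero if there are infinitely many.

\begin{theorem}\label{thm structure}
Let $N=2$ and assume {\rm (A1)} and {\rm (A2)}. There is a random set $\mathcal P\subset D$ such that
$L_a\cap\mathcal P=\emptyset$ a.s. for each fixed $a$, and such that, with probability one, the following
statements hold for all $a\in\R$ simultaneously.
\begin{itemize}
\item[(a).] $\mathcal P$ is countable, and $L_a$ contains at most one point of $\mathcal P$.
\item[(b).] If $\Gamma$ is a nontrivial contour at level $a$, then $\Gamma\setminus\mathcal P$ is a
one-dimensional topological manifold without boundary. Each component of $\Gamma\setminus\mathcal P$ lies
in the boundary of exactly one upward bubble and exactly one downward bubble at level $a$.
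\item[(c).] A nontrivial compact contour is a Jordan curve if it misses $\mathcal P$. It is a bouquet with
base point $p$ if it contains $p\in\mathcal P$.
\item[(d).] If $X-a$ takes both signs in a box $R$, then $L_a\cap R$ contains a Jordan arc.
\end{itemize}
\end{theorem}

For the self-similar examples, closed curves occur at every level.

\begin{theorem}\label{thm exist}
Let $X$ be the Brownian sheet or, more generally, one of the fields \eqref{eq fbs} and \eqref{eq fbm} with
$N=2$ and $H\in(0,1)$. With probability one, for every $a\in\R$, infinitely many contours at level $a$ are
Jordan curves.
\end{theorem}

\begin{remark}{\rm
\begin{itemize}
\item[(i).] Additive Brownian motion satisfies (A1) and (A2), so Theorem \ref{thm structure} also describes
all the levels of the field studied in \cite{DM01}. It applies as well to the solution of the stochastic heat
equation with additive space-time white noise on $(0,\infty)\times\R$; see Remark \ref{rem examples}.
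\item[(ii).] Conditions (A1) and (A2) are preserved when a deterministic H\"older function is added to $X$,
whatever the level sets of that function look like.
\item[(iii).] We expect that a bouquet of the Brownian sheet has at most two loops, as for a Morse
function. We do not prove this.
\end{itemize}}
\end{remark}

The next result holds for any number of parameters.

\begin{theorem}\label{thm lc}
Let $N\ge2$ and assume {\rm (A1)} and {\rm (A2)}. With probability one, for all $a\in\R$:
\begin{itemize}
\item[(a).] every contour at level $a$ is locally connected and arcwise connected;
\item[(b).] for every $\delta>0$, each compact subset of $D$ meets only finitely many contours at level $a$
of diameter larger than $\delta$.
\end{itemize}
\end{theorem}

We turn to the regularity of the arcs. A set $J$ with a H\"older parametrization of order $\nu$ has upper box
dimension $\overline{\dim}_{\rm B}J\le1/\nu$. Hence the threshold in the following theorem cannot be raised.

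\begin{theorem}\label{thm holder}
Let $N=2$ and assume {\rm (A1)--(A3)}.
\begin{itemize}
\item[(a).] With probability one, every Jordan arc $J$ contained in a level set has a parametrization that is
H\"older continuous of order $\nu$, for each $\nu<1/\overline{\dim}_{\rm B}J$.
\item[(b).] For each fixed $a$, almost surely, every order $\nu<1/(2-H)$ is attained for all arcs in $L_a$.
For the Brownian sheet this means every $\nu<2/3$.
\end{itemize}
\end{theorem}

All these theorems come from the fact that a bubble cannot be both long and low. Fix a box $R$. For $t\in R$,
$r>0$ and $a\in\R$, let
\begin{equation}\label{eq C}
C_a(t,r)=\text{the component of }R\cap Q(t,r)\cap\{X>a\}\text{ that contains }t,
\end{equation}
with $C_a(t,r)=\emptyset$ if $X(t)\le a$. We call $C_a(t,r)$ \emph{crossing} if it meets $\partial Q(t,r)$.
Our last theorem is a Chung-type lower bound, uniform in the location and in the level. For one-parameter
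Brownian motion, its counterpart follows from the modulus of non-differentiability of Cs\"org\H o and
R\'ev\'esz \cite{CR79}.

\begin{theorem}\label{thm chung}
Assume {\rm (A1)} and {\rm (A2)}. Let $R$ and $\beta$ satisfy \eqref{eq beta}, and let $\theta>\beta$. With
probability one there is an $r_0>0$ such that
\begin{equation}\label{eq chung}
\sup_{s\in C_a(t,r)}X(s)>a+r^{\theta}
\end{equation}
for all $a\in\R$, $t\in R$ and $0<r\le r_0$ for which $C_a(t,r)$ is crossing. Under {\rm (A3)}, this statement
holds for every $\theta>H$ and fails for every $\theta<H$.
\end{theorem}

Our method resembles in outline that of Wang and Xiao \cite{WX22}. They write the generalized fractional Brownian
motion as a sum
\begin{equation}\label{eq decom}
X=Y+Z
\end{equation}
of independent processes, with $Y$ smooth and $Z$ rough. Using one-sided local nondeterminism, they bound the
small ball probabilities of $Z$ and deduce Chung's law of the iterated logarithm. We also pass from a
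decomposition \eqref{eq decom} to small ball probabilities and then to a Chung-type law, but we exchange the
roles of the two summands. We freeze $Z$ and let $Y$ consist of nonnegative smooth functions with independent
coefficients, which are revealed one at a time as the cube $Q(t,r)$ grows.

The difficulty is that the supremum in \eqref{eq chung} runs over a random set of unknown shape. We get around
it by monotonicity: raising a coefficient of $Y$ enlarges this set and lifts the field on it. Monotonicity in
independent coefficients is used in a similar way in Wegner estimates \cite{Sto00}. The passage from the number
of crossings of annuli to H\"older parametrizations is due to Aizenman and Burchard \cite{AB99}.

Section \ref{sec decom} constructs the decomposition and treats the examples. Section \ref{sec small} contains
the small ball estimates, and Section \ref{sec chung} makes them uniform in the level. Section \ref{sec top}
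draws the topological consequences inside a box. Theorems \ref{thm structure}--\ref{thm chung} are proved in
Section \ref{sec proofs}.

\section{The decomposition of $X$}\label{sec decom}

We begin with a standard property of reproducing kernels, in the form in which we use it.

\begin{lemma}\label{lem split}
Let $K\subset D$ be compact, let $h_1,\dots,h_k$ be continuous functions on $K$, and let $\sigma>0$ satisfy
$\sigma^2\sum_j\|h_j\|_K^2\le1$. Then $X|_K$ has the same law as
\[
Y+Z,\qquad Y=\sigma\sum_{j=1}^k\xi_jh_j,
\]
where $\xi_1,\dots,\xi_k$ are independent standard normal variables and $Z$ is a continuous Gaussian field
independent of them.
\end{lemma}

\begin{proof}
By \eqref{eq norm}, the kernel $\Cov(X(s),X(t))-\sigma^2\sum_jh_j(s)h_j(t)$ is nonnegative definite on $K$. Let
$Z$ be a Gaussian field with this covariance and with the mean of $X$, independent of $(\xi_j)$. Then $Y+Z$ has
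the finite-dimensional distributions of $X|_K$. It therefore has a continuous modification, and so does $Z$.
\end{proof}

\begin{lemma}\label{lem beta}
Under {\rm (A2)}, for every box $R$ there is a $\beta>0$ for which \eqref{eq beta} holds.
\end{lemma}

\begin{proof}
Consider the linear map from the Fr\'echet space $C^\infty(\R)$ to $\mathcal H(R)$ that sends $\psi$ to
$s\mapsto\psi(s_i)$. Its graph is closed, since convergence in either space implies pointwise convergence. By the
closed graph theorem, there are $m\ge1$ and $c_{2,1}<\infty$ such that the image of $\psi$ has norm at most
$c_{2,1}\max_{l\le m}\sup|\psi^{(l)}|$. Apply this to $\psi((\cdot-t_i)/r)$. As $\|h\|_K$ is nondecreasing in
$K$, we get \eqref{eq beta} with $\beta=m$.
\end{proof}

\begin{proposition}\label{prop examples}
The fields \eqref{eq fbs} and \eqref{eq fbm} satisfy {\rm (A1)--(A3)}.
\end{proposition}

\begin{proof}
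In both cases $\E[(X(s)-X(t))^2]\le c|s-t|^{2H}$ on compact sets. So (A1) holds for all $\alpha<H$ by
Kolmogorov's criterion. Below, $\|\cdot\|_{(m)}$ denotes the norm of the Sobolev space $W^{m,2}$, and $K\subset D$
is compact.

For \eqref{eq fbm}, the spectral representation reads
\[
\Var\Big(\sum_lu_lX(t^l)\Big)
=c\int_{\R^N}\Big|\sum_lu_l\big(e^{i\langle t^l,\lambda\rangle}-1\big)\Big|^2\frac{d\lambda}{|\lambda|_2^{2H+N}}.
\]
Every $g\in C_c^\infty(D)$ vanishes at the origin, so
$g(t)=(2\pi)^{-N}\int(e^{i\langle t,\lambda\rangle}-1)\widehat g(\lambda)\,d\lambda$. The Cauchy--Schwarz
inequality gives
\begin{equation}\label{eq sob}
\|g\|_K\le c\,\|g\|_{(H+N/2)}.
\end{equation}
This implies (A2). Choose $\chi\in C_c^\infty(D)$ equal to $1$ on $R$, and $\Psi\in C_c^\infty(\R^N)$ with
$\Psi(u)=\psi(u_i)$ on $Q(0,1)$. The function $g(s)=\chi(s)\Psi((s-t)/r)$ agrees with $\psi^i_{t,r}$ on
$R\cap Q(t,r)$. Multiplication by $\chi$ is bounded on Sobolev spaces, so scaling gives
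$\|g\|_{(H+N/2)}\le cr^{-H}$ for $r\le1$. Thus \eqref{eq beta} holds with $\beta=H$.

For \eqref{eq fbs}, the spectral representation is a product of one-dimensional ones. The argument for
\eqref{eq sob} now gives
\[
\|g_1\otimes\dots\otimes g_N\|_K\le c\prod_{j=1}^N\|g_j\|_{(H+1/2)},\qquad g_j\in C_c^\infty((0,\infty)),
\]
and (A2) follows. Let $\chi\in C_c^\infty((0,\infty))$ equal $1$ on all the projections of $R$. Taking
$g_i=\chi\,\psi((\cdot-t_i)/r)$ and $g_j=\chi$ for $j\ne i$, we obtain \eqref{eq beta} with $\beta=H$.
\end{proof}

\begin{remark}\label{rem examples}{\rm
For additive Brownian motion on $(0,\infty)^2$, (A2) follows from the Cameron--Martin space of each summand.
Next let $X$ solve $\partial_1X=\partial_2^2X+\dot B$ on $D=(0,\infty)\times\R$ with zero initial value. Each
$g\in C_c^\infty(D)$ solves the same equation with $\dot B$ replaced by $\partial_1g-\partial_2^2g$. Hence
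$\|g\|_K\le\|\partial_1g-\partial_2^2g\|_{L^2}$, which gives (A2). Condition (A1) is classical in both cases.}
\end{remark}

\section{Small ball probabilities over the bubbles}\label{sec small}

In this section and the next, $R$ is a fixed box and $\beta$ satisfies \eqref{eq beta}. The set $C_a(t,r)$ is
connected and relatively open in the convex set $R\cap Q(t,r)$, so it is path connected. For $\ep>0$, define the
random set of levels
\begin{equation}\label{eq I}
I(t,r,\ep)=\big\{a\in\R:\ C_a(t,r)\text{ is crossing, and }X\le a+\ep\text{ on }C_a(t,r)\big\}.
\end{equation}
The property that $C_a(t,r)$ is crossing is witnessed by a path on which $X>a$, and so is the property that it
contains a point where $X>a+\ep$. Both are therefore open conditions on $(a,X)\in\R\times C(R)$. This ensures the
measurability of the quantities below.

\begin{lemma}\label{lem I}
\begin{itemize}
\item[(i).] $I(t,r,\ep)$ is an interval, possibly empty, contained in $[X(t)-\ep,X(t))$.
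\item[(ii).] $I(t,r,\ep)\subset I(t,r',\ep)$ for $0<r'\le r$.
\item[(iii).] $I(t,r,\ep)$ depends only on the restriction of $X$ to $R\cap Q(t,r)$. Adding a constant to this
restriction translates $I(t,r,\ep)$ by the same constant.
\end{itemize}
\end{lemma}

\begin{proof}
The set $C_a(t,r)$ decreases as $a$ increases. So the first condition in \eqref{eq I} is preserved when $a$
decreases, and the second when $a$ increases. Together they force $a<X(t)\le a+\ep$. This proves (i). For (ii),
note that $C_a(t,r')\subset C_a(t,r)$, and stop a path from $t$ to $\partial Q(t,r)$ when it first meets
$\partial Q(t,r')$. Part (iii) is clear.
\end{proof}

We write $\mathcal L(I)$ for the length of an interval $I$. The next proposition is our basic estimate.

\begin{proposition}\label{prop small}
For every integer $k\ge1$ there are finite constants $c_{3,1}$ and $c_{3,2}$ such that, for all $t\in R$,
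$r,\ep\in(0,1]$ and $a\in\R$,
\begin{align}
\PP\big\{a\in I(t,r,\ep)\big\}&\le c_{3,1}\big(\ep r^{-\beta}\big)^k,\label{eq small}\\
\E\big[\mathcal L(I(t,r,\ep))\big]&\le c_{3,2}\big(\ep r^{-\beta}\big)^k.\label{eq length}
\end{align}
\end{proposition}

\begin{proof}
For $1\le j\le k$, fix a nonnegative $\psi_j\in C_c^\infty(\R)$ with $\psi_j(\pm j/k)=1$ and $\psi_j(u)=0$ for
$|u|\le(j-1)/k$. Put $r_j=jr/k$ and
\[
h_j(s)=\sum_{i=1}^N\psi_j\Big(\frac{s_i-t_i}{r}\Big).
\]
Then
\begin{equation}\label{eq hj}
h_j\ge0,\qquad h_j=0\ \text{ on }Q(t,r_{j-1}),\qquad h_j\ge1\ \text{ on }\partial Q(t,r_j).
\end{equation}
By \eqref{eq beta} and Lemma \ref{lem split}, we may assume that
\[
X=Z+\sigma\sum_{j=1}^k\xi_jh_j\quad\text{on }R\cap Q(t,r),\qquad \sigma=c_{3,3}\,r^\beta,
\]
where $c_{3,3}>0$ does not depend on $t$ or $r$.

Let $F_j=\{a\in I(t,r_j,\ep)\}$. Lemma \ref{lem I} and \eqref{eq hj} show that $F_1\supset\dots\supset F_k$, and
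that $F_j$ is determined by $Z,\xi_1,\dots,\xi_j$.

Fix $Z,\xi_1,\dots,\xi_{j-1}$, and suppose that $F_j$ occurs when $\xi_j=x$. Then there is a path in
$R\cap Q(t,r_j)$ from $t$ to a point $s\in\partial Q(t,r_j)$ along which $X>a$. Replace $x$ by any
$x'\ge x+\ep/\sigma$. Since $h_j\ge0$, the new field exceeds $a$ along the same path, so $s$ still belongs to
$C_a(t,r_j)$. Since $h_j(s)\ge1$, the new field exceeds $a+\ep$ at $s$. Thus $F_j$ does not occur when $\xi_j=x'$.

It follows that the values of $\xi_j$ for which $F_j$ occurs form a set of diameter at most $\ep/\sigma$. The
standard normal density is less than $1$, so
\[
\PP\big(F_j\,\big|\,Z,\xi_1,\dots,\xi_{j-1}\big)\le\ep/\sigma .
\]
Conditioning successively gives $\PP(F_k)=\PP(F_1\cap\dots\cap F_k)\le(\ep/\sigma)^k$, which is \eqref{eq small}.

By Lemma \ref{lem I} (i), and by \eqref{eq small} with $2k$ in place of $k$,
\[
\PP\big\{a\in I(t,r,\ep)\big\}\le c\,\big(\ep r^{-\beta}\big)^k\,\PP\big\{|X(t)-a|\le1\big\}^{1/2}.
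\]
The mean and variance of $X$ are bounded on $R$, so the integral of the last factor over $a\in\R$ is bounded
uniformly in $t$. Fubini's theorem now yields \eqref{eq length}.
\end{proof}

Proposition \ref{prop small} says that $I(t,r,\ep)$ is very short, whereas we need it to be empty. As a step in
this direction, we show that two such intervals attached to separated cubes rarely meet.

\begin{proposition}\label{prop two}
For every integer $k\ge1$ there is a finite constant $c_{3,4}$ such that
\begin{equation}\label{eq two}
\PP\big\{I(q,r,\ep)\cap I(q',r,\ep)\ne\emptyset\big\}\le c_{3,4}\,r^{-\beta}\big(\ep r^{-\beta}\big)^k
\end{equation}
for all $\ep\in(0,1]$, $r\in(0,1/6]$ and $q,q'\in R$ with $3r\le|q-q'|\le5r$.
\end{proposition}

\begin{proof}
Choose $i$ with $|q_i-q_i'|\ge3r$. Fix $\psi\in C_c^\infty(\R)$ that equals $1$ on $[-1/6,1/6]$ and vanishes outside
$(-1/3,1/3)$. The function $h=\psi^i_{q,6r}$ equals $1$ on $Q(q,r)$ and $0$ on $Q(q',r)$, and both cubes lie in
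$Q(q,6r)$. By \eqref{eq beta} and Lemma \ref{lem split}, we may assume that $X=Z+\sigma\xi h$ on $R\cap Q(q,6r)$,
with $\sigma=c_{3,5}\,r^\beta$.

Let $I$ and $I'$ be the intervals \eqref{eq I} at $q$ and $q'$ computed from $Z$. By Lemma \ref{lem I} (iii),
\[
I(q,r,\ep)=I+\sigma\xi,\qquad I(q',r,\ep)=I'.
\]
Given $Z$, these meet only if $\sigma\xi$ falls in the interval $I'-I$, whose length is at most
$\mathcal L(I)+\mathcal L(I')$. So the probability in \eqref{eq two} is at most
\[
\sigma^{-1}\E\big[\mathcal L(I)+\mathcal L(I')\big]
=\sigma^{-1}\E\big[\mathcal L(I(q,r,\ep))+\mathcal L(I(q',r,\ep))\big],
\]
and \eqref{eq length} applies.
\end{proof}

\section{A Chung-type bound for all levels}\label{sec chung}

A bubble may be too thin to contain a point of any prescribed grid, so a union bound alone does not suffice. We
combine it with a descent through the scales.

\begin{proposition}\label{prop chung}
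Let $\theta>\beta$ and $\lambda>\max\{1,\theta/\alpha\}$. With probability one there is an $n_0$ such that the
following holds for all $\rho=2^{-n}$ with $n\ge n_0$, all $t\in R$ and all $a\in\R$. If $C_a(t,\rho)$ is crossing,
then it contains a point $v$ such that
\begin{equation}\label{eq fat}
X(v)>a+\rho^\theta\qquad\text{and}\qquad X>a\ \text{ on }R\cap Q(v,\rho^\lambda).
\end{equation}
\end{proposition}

\begin{proof}
For $\rho=2^{-n}$, choose a set $G_n\subset R$ of at most $c\rho^{-N\lambda}$ points such that every point of $R$ is
within distance $\rho^\lambda$ of $G_n$. Put $r=\rho/8$ and consider the property
\begin{equation}\label{eq disjoint}
I(q,r,\rho^\theta)\cap I(q',r,\rho^\theta)=\emptyset\quad\text{for all }q,q'\in G_n\text{ with }3r\le|q-q'|\le5r.
\end{equation}
By Proposition \ref{prop two}, it fails with probability at most $c\,\rho^{-2N\lambda-\beta+k(\theta-\beta)}$. This is
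summable in $n$ when $k$ is large. By the Borel--Cantelli lemma and (A1), there is a.s. an $n_0$ such that, for all
$n\ge n_0$, we have \eqref{eq disjoint}, $\rho^\lambda\le\rho/64$, and
\begin{equation}\label{eq osc}
|X(s)-X(s')|\le(\rho/64)^\theta\quad\text{for all }s,s'\in R\text{ with }|s-s'|\le\rho^\lambda .
\end{equation}
The remaining argument is deterministic. By \eqref{eq osc}, the first assertion in \eqref{eq fat} implies the second.

Fix $a\in\R$. Call a path $\gamma$ with starting point $t$ \emph{low at scale $\rho$} if it lies in $C_a(t,\rho)$, it
ends on $\partial Q(t,\rho)$, and $X\le a+\rho^\theta$ on all of $C_a(t,\rho)$. We must show that no path is low at a
scale $\rho=2^{-n}$ with $n\ge n_0$. We first prove that
\begin{equation}\label{eq descent}
\text{a path that is low at such a scale $\rho$ has a subpath that is low at scale $\rho/64$.}
\end{equation}

Let $\gamma$ start at $t$ and be low at scale $\rho$, and put $\rho'=\rho/64$. Pick a point $t'$ on $\gamma$ with
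$|t'-t|=\rho/2$. Follow $\gamma$ from $t$ until it first meets $\partial Q(t,\rho')$, and from $t'$ until it first
meets $\partial Q(t',\rho')$. Suppose that neither of these two subpaths is low at scale $\rho'$. Then there are points
\[
v\in C_a(t,\rho'),\quad v'\in C_a(t',\rho')\qquad\text{with}\qquad X(v),\,X(v')>a+(\rho')^\theta .
\]
Both belong to $C_a(t,\rho)$. Choose $q,q'\in G_n$ within distance $\rho^\lambda$ of $v,v'$ respectively. Then
$|q-t|\le\rho/32$ and $|q'-t'|\le\rho/32$. Hence $3r\le|q-q'|\le5r$, and the cubes $Q(q,r)$ and $Q(q',r)$ lie in the
interior of $Q(t,\rho)$. By \eqref{eq osc}, $X>a$ on the segments $[v,q]$ and $[v',q']$, so $q,q'\in C_a(t,\rho)$.

Consequently $C_a(q,r)\subset C_a(t,\rho)$, and so $X\le a+\rho^\theta$ on $C_a(q,r)$. Moreover, $C_a(t,\rho)$ contains a
path from $q$ to $\partial Q(t,\rho)$. This path leaves $Q(q,r)$, so $C_a(q,r)$ is crossing. Thus
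$a\in I(q,r,\rho^\theta)$, and in the same way $a\in I(q',r,\rho^\theta)$. This contradicts \eqref{eq disjoint} and proves
\eqref{eq descent}.

Now suppose that $\gamma$ is low at scale $\rho=2^{-n}$ with $n\ge n_0$. Applying \eqref{eq descent} $j$ times, we find a
point of $\gamma$ at which $X\le a+(64^{-j}\rho)^\theta$. As $j$ is arbitrary, $\min_\gamma X\le a$. This is impossible,
because $\gamma$ is a compact subset of $\{X>a\}$.
\end{proof}

The field $-X$ also satisfies our assumptions. From now on we work on an event of probability one on which Proposition
\ref{prop chung} holds for $X$ and for $-X$, in every rational box and for all admissible rational $\theta$ and $\lambda$.
Every statement below about $\{X>a\}$ then holds for $\{X<a\}$ as well.

\section{Bubbles and contours in a box}\label{sec top}

A \emph{continuum} is a nonempty compact connected set. We use the following classical facts; see Kuratowski
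\cite{Kur68}, \S50 for (T1) and (T2), \S57 for (T3), \S61.II for (T4), and \S47 for (T5).
\begin{itemize}
\item[(T1)] A continuum is locally connected if, for every $\delta>0$, it is a finite union of continua of diameter less
than $\delta$.
\item[(T2)] A connected, locally connected, locally compact metric space is arcwise connected.
\item[(T3)] If $M$ is a continuum in a box $R$ and $\Omega$ is a component of $R\setminus M$, then the boundary of $\Omega$
relative to $R$ is connected. This is the unicoherence of $R$.
\item[(T4)] Let $M\subset\R^2$ be a locally connected continuum with more than one point, such that $M\setminus\{x\}$ is
connected for all $x$. Then the boundary of each component of $\R^2\setminus M$ is a Jordan curve.
\item[(T5)] If $\Gamma$ is connected, relatively closed in $D$, and not contained in the box $R$, then every component of
$\Gamma\cap R$ meets $\partial R$.
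\end{itemize}

\subsection{Bubbles}

\begin{proposition}\label{prop bubbles}
The following statements hold for every rational box $R$ and every $a\in\R$.
\begin{itemize}
\item[(a).] For each $\delta>0$, only finitely many components of $R\cap\{X>a\}$ have diameter larger than $\delta$.
\item[(b).] The closure of each component $U$ of $R\cap\{X>a\}$ is locally connected.
\item[(c).] Let $N=2$, let $U$ be as in {\rm (b)}, and let $\Omega$ be a component of $\R^2\setminus\overline U$. Then
$\partial\Omega$ is a Jordan curve, and $\partial\Omega\cap\inte R\subset L_a$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\rho=2^{-n}$ with $n\ge n_0$, and let $U$ be a component with $\diam U>2\rho$. For every $t\in U$ the set $C_a(t,\rho)$
is crossing, so it contains a point $v$ satisfying \eqref{eq fat}. The set $C_a(t,\rho)\cup(R\cap Q(v,\rho^\lambda))$ is a
connected subset of $U$ of diameter at most $3\rho$. It contains $t$ and a point of the grid $G_n$ from the proof of
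Proposition \ref{prop chung}. Therefore
\begin{equation}\label{eq cover}
U=\bigcup_{q\in G_n\cap U}C_a(q,3\rho).
\end{equation}
In particular, $U$ meets the finite set $G_n$, which gives (a). Taking closures in \eqref{eq cover} and applying (T1) gives (b).

For (c), put $U_0=U\cap\inte R$. This open set is dense in $U$. It is connected, because a homothety close to the identity
pushes any path in $U$ into $U_0$. For every $x$, the set $U_0\setminus\{x\}$ is then connected and dense in
$\overline U\setminus\{x\}$, so the latter is connected. By (b) and (T4), $\partial\Omega$ is a Jordan curve.

Finally, $\partial\Omega\subset\overline U\subset\{X\ge a\}$. A point of $\overline U\cap\inte R$ at which $X>a$ belongs to the
open set $U_0$, and so it does not belong to $\partial\Omega$.
\end{proof}

Part (c) already produces arcs in the level sets. To identify whole contours, we have to single out the levels at which
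connections appear.

\subsection{Critical levels}

For rational boxes $A,A'\subset R$, define
\[
\ell^+(R,A,A')=\sup_\gamma\min_\gamma X,\qquad \ell^-(R,A,A')=\inf_\gamma\max_\gamma X,
\]
where $\gamma$ ranges over the paths in $R$ from $A$ to $A'$. These are continuous functions of $X|_R$. For a rational box $R$,
let $\mathcal C(R)$ be the countable set of all these numbers. Define
\begin{equation}\label{eq P}
\begin{split}
\mathcal P=\{p\in D:\ &\text{every neighborhood of $p$ contains}\\
&\text{a rational box $R$ with }X(p)\in\mathcal C(R)\}.
\end{split}
\end{equation}

\begin{lemma}\label{lem critical}
Almost surely, $\mathcal P$ is countable and $X$ is injective on $\mathcal P$. For each fixed $a$, we have
$L_a\cap\mathcal P=\emptyset$ a.s.
\end{lemma}

\begin{proof}
Two disjoint rational boxes $R,R'$ have disjoint projections on some axis. By (A2), there is an $h\in\mathcal H(R\cup R')$ equal
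to $1$ on $R$ and to $0$ on $R'$. Write $X=Z+\sigma\xi h$ as in Lemma \ref{lem split}. Given $Z$, the set $\mathcal C(R')$ is fixed,
and $\mathcal C(R)$ is a fixed countable set translated by $\sigma\xi$. Hence $\mathcal C(R)\cap\mathcal C(R')=\emptyset$ a.s.
Likewise, $a\notin\mathcal C(R)$ a.s. for each fixed $a$, which proves the last assertion.

Thus, almost surely, $\mathcal C(R)\cap\mathcal C(R')=\emptyset$ for all disjoint rational boxes. By \eqref{eq P}, $X$ is then
injective on $\mathcal P$. It maps $\mathcal P$ into the countable set $\bigcup_R\mathcal C(R)$.
\end{proof}

We assume from now on that the first assertion of Lemma \ref{lem critical} holds.

\subsection{Contours}

\begin{proposition}\label{prop contours}
Let $R$ be a rational box and let $a\notin\mathcal C(R)$.
\begin{itemize}
\item[(a).] Distinct components of $R\cap\{X>a\}$ have disjoint closures.
\item[(b).] Each component $K$ of $L_a\cap R$ with more than one point is contained in $\overline{U^+}\cap\overline{U^-}$, for some
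components $U^+$ of $R\cap\{X>a\}$ and $U^-$ of $R\cap\{X<a\}$.
\item[(c).] For each $\delta>0$, only finitely many components of $L_a\cap R$ have diameter larger than $\delta$.
\item[(d).] If $N=2$, each $K$ as in {\rm (b)} is a Jordan curve or a Jordan arc with both endpoints on $\partial R$.
\end{itemize}
\end{proposition}

\begin{proof}
We first note the following fact.
\begin{itemize}
\item[($*$)] If a continuum in $R\cap\{X\ge a\}$ meets two rational boxes $A,A'\subset R$, then some component of $R\cap\{X>a\}$ meets
both of them.
\end{itemize}
Indeed, for each $a'<a$ the continuum lies in one component of $R\cap\{X>a'\}$, and this component is path connected. Hence
$\ell^+(R,A,A')\ge a$. The inequality is strict because $a\notin\mathcal C(R)$, and ($*$) follows.

(a). Suppose that $\overline U\cap\overline{U'}\ne\emptyset$. Apply ($*$) to the continuum $\overline U\cup\overline{U'}$ and to rational
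boxes $A\subset U$ and $A'\subset U'$. This gives $U=U'$.

(b). Let $x\ne y$ be points of $K$, and apply ($*$) to rational boxes that shrink to $x$ and to $y$. The resulting components eventually
have diameter larger than $|x-y|/2$. By Proposition \ref{prop bubbles} (a), one of them occurs infinitely often, and its closure contains
both $x$ and $y$. Keep $x$ fixed. By (a), this component does not depend on $y$, and we call it $U^+$. The same argument for $-X$ gives
$U^-$.

(c). Let $K,U^+,U^-$ be as in (b). The set $U^-$ misses $\overline{U^+}$, so it lies in a component $\Omega$ of
$R\setminus\overline{U^+}$. The boundary of $\Omega$ relative to $R$ is $\overline\Omega\cap\overline{U^+}$. It contains $K$, and it is
connected by (T3). It is also contained in $L_a$, because the points of $\overline{U^+}$ at which $X>a$ form the relatively open set
$U^+$. Hence it equals $K$.

Thus $K$ is determined by the pair $(U^+,U^-)$. Both of these sets have diameter at least $\diam K$, so (c) follows from Proposition
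\ref{prop bubbles} (a).

(d). Now let $\Omega$ be the component of $\R^2\setminus\overline{U^+}$ that contains $U^-$. Then $K\subset\partial\Omega$, and
$\partial\Omega$ is a Jordan curve by Proposition \ref{prop bubbles} (c). So $K$ is either this curve or a subarc of it. If such a subarc
had an endpoint in $\inte R$, it could be prolonged along $\partial\Omega\cap\inte R\subset L_a$. This is impossible, since $K$ is a
component of $L_a\cap R$.
\end{proof}

The next lemma holds at every point, including those of $\mathcal P$.

\begin{lemma}\label{lem local}
Let $p\in D$ and $a=X(p)$. For every sufficiently small rational box $R$ with $p\in\inte R$, there is an open neighborhood $V\subset R$ of
$p$ such that every component of $L_a\cap R$ that meets both $V$ and $\partial R$ contains $p$.
\end{lemma}

\begin{proof}
Given $R$, choose $\eta>0$ with $Q(p,\eta)\subset\inte R$. It suffices to show that only finitely many components of $L_a\cap R$ meet both
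$Q(p,\eta)$ and $\partial R$. Indeed, these components are compact, so those that miss $p$ also miss a neighborhood of $p$.

If $p\notin\mathcal P$, then $a\notin\mathcal C(R)$ for all small $R$, and Proposition \ref{prop contours} (c) applies.

Let $p\in\mathcal P$, and suppose that there are infinitely many such components $K_1,K_2,\dots$. Choose $p_n\in K_n\cap\partial Q(p,\eta)$.
After passing to a subsequence, $p_n\to p'\in L_a$. Since $p'\ne p$, Lemma \ref{lem critical} gives $p'\notin\mathcal P$. Apply the case
already proved to $p'$, with a box $R'\subset\inte R$. By (T5), the component of $L_a\cap R'$ that contains $p_n$ meets $\partial R'$. For large
$n$ it therefore contains $p'$. So $p'\in K_n$ for all large $n$, although the sets $K_n$ are disjoint. This contradiction proves the lemma.
\end{proof}

\section{Proofs of the main theorems}\label{sec proofs}

We record one consequence of Lemma \ref{lem local}. Let $p$ belong to a nontrivial contour $\Gamma$ at level $a$. Take $R$ and $V$ as in that
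lemma, with $R$ so small that $\Gamma\not\subset R$. Let $K_p$ be the component of $L_a\cap R$ that contains $p$. By (T5),
\begin{equation}\label{eq local}
K_p\cap\partial R\ne\emptyset\qquad\text{and}\qquad \Gamma\cap V\subset K_p\subset\Gamma\cap R .
\end{equation}

\subsection{Proof of Theorem \ref{thm structure}}

Let $\mathcal P$ be given by \eqref{eq P}. Part (a) and the assertion about a fixed level are contained in Lemma \ref{lem critical}.

(b). Let $p\in\Gamma\setminus\mathcal P$, and take $R$ in \eqref{eq local} so small that $a\notin\mathcal C(R)$. By Proposition
\ref{prop contours} (d), $K_p$ is a Jordan curve, or a Jordan arc of which $p$ is not an endpoint. Since $\Gamma\cap V=K_p\cap V$, the point $p$ has
a neighborhood in $\Gamma$ that is homeomorphic to $\R$. As $\Gamma$ contains at most one point of $\mathcal P$, the set $\Gamma\setminus\mathcal P$ is
a manifold.

By Proposition \ref{prop contours} (b), $K_p\subset\overline{U^+}$ for a component $U^+$ of $R\cap\{X>a\}$. So $\Gamma\cap V$ lies in the boundary of
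the upward bubble that contains $U^+$.

Let $U$ be any upward bubble at level $a$ with $p\in\overline U$. Either $U\subset R$, or every component of $U\cap R$ meets $\partial R$. By Proposition
\ref{prop bubbles} (a), only finitely many components of $U\cap R$ meet a small neighborhood of $p$. One of them therefore has $p$ in its closure, and it
equals $U^+$ by Proposition \ref{prop contours} (a).

Thus each $p\in\Gamma\setminus\mathcal P$ lies in the boundary of exactly one upward bubble at level $a$, and this bubble is a locally constant function
of $p$. It is therefore constant on each component of $\Gamma\setminus\mathcal P$. The same argument applies to downward bubbles.

(c). A connected one-dimensional manifold in $\R^2$ is homeomorphic to the circle if it is compact, and to $\R$ otherwise. This proves the first assertion.

Suppose that $\Gamma$ is compact and $\Gamma\cap\mathcal P=\{p\}$. The components $\Lambda_j$ of the manifold $\Gamma\setminus\{p\}$ are at most countable in
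number. Each is open in $\Gamma$ and closed in $\Gamma\setminus\{p\}$. None is compact, because $\Gamma$ is connected. So $\Lambda_j$ is homeomorphic to $\R$,
and the compact set $\Lambda_j\cup\{p\}$ is its one-point compactification, that is, a Jordan curve. For every open $O\ni p$, the compact set
$\Gamma\setminus O$ meets only finitely many of the disjoint open sets $\Lambda_j$. Hence $\Gamma$ is a bouquet.

(d). After shrinking $R$, we may assume that it is rational and that $X(x)>a>X(y)$ for some $x,y\in\inte R$. Let $U$ be the component of $R\cap\{X>a\}$ that
contains $x$, and let $\Omega$ be the component of $\R^2\setminus\overline U$ that contains $y$. The segment $[x,y]$ meets $\partial\Omega$. By Proposition
\ref{prop bubbles} (c), a short subarc of $\partial\Omega$ around a point of intersection lies in $L_a\cap R$. \qed

\subsection{Proof of Theorem \ref{thm exist}}

Let $R=[4,6]^2$ and $t^0=(5,5)$, so that the boxes $2^nR$, $n\ge0$, are disjoint. The field is self-similar with index $\kappa=2H$ in case \eqref{eq fbs} and
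$\kappa=H$ in case \eqref{eq fbm}. Its Lamperti transform
\[
X_n(t)=2^{-n\kappa}X(2^nt),\qquad t\in R,
\]
is a stationary Gaussian sequence with values in $C(R)$. From \eqref{eq fbs} and \eqref{eq fbm},
\[
\E\big[X_0(s)X_n(t)\big]=O\big(2^{-nH}+2^{-n(1-H)}\big).
\]
Since these covariances tend to zero, the sequence is mixing.

Let $E_n$ be the event that $X_n(t^0)>1$ and $X_n<-1$ on $\partial R$. The function
\[
h(t)=1-2(t_1-5)^2-2(t_2-5)^2
\]
belongs to $\mathcal H(R)$ by (A2). It satisfies $h(t^0)=1$, and $h\le-1$ on $\partial R$. If $X=Z+\sigma\xi h$ as in Lemma \ref{lem split}, then, given $Z$, the
event $E_0$ occurs for all large values of $\xi$. Thus $\PP(E_0)>0$. By the ergodic theorem, a.s. infinitely many $E_n$ occur.

Let $a\in\R$. Suppose that $E_n$ occurs and that $2^{n\kappa}>|a|$. By Theorem \ref{thm structure} (d), a nontrivial contour at level $a$ meets $2^nR$. It does not
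meet $\partial(2^nR)$, so it is a compact subset of $2^nR$. In this way we obtain infinitely many nontrivial compact contours at level $a$. At most one of them meets
$\mathcal P$, and the others are Jordan curves by Theorem \ref{thm structure} (c). \qed

\subsection{Proof of Theorem \ref{thm lc}}

(a). By \eqref{eq local}, every point of a nontrivial contour $\Gamma$ has arbitrarily small connected neighborhoods in $\Gamma$. Hence $\Gamma$ is locally connected.
It is also locally compact, being closed in $D$, so it is arcwise connected by (T2).

(b). Suppose that distinct contours $\Gamma_1,\Gamma_2,\dots$ at level $a$, all of diameter larger than $\delta$, contain points $p_n\to p\in D$. Apply Lemma
\ref{lem local} at $p$ with $\diam R<\delta$. By (T5), the component of $L_a\cap R$ that contains $p_n$ meets $\partial R$. Hence $p\in\Gamma_n$ for all large $n$, which
is impossible. \qed

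\subsection{Proof of Theorem \ref{thm holder}}

(a). Let $J\subset L_a$ be a Jordan arc, and put $d=\overline{\dim}_{\rm B}J$. If $J$ passes through a point of $\mathcal P$, we cut it there and treat the two pieces
separately. By Theorem \ref{thm structure} (b), we may then assume that $J\subset\partial U$ for an upward bubble $U$ at level $a$.

Fix a rational $\lambda>1$. By (A3), Proposition \ref{prop chung} applies with this $\lambda$ in every rational box, on taking $\theta$ and $\alpha$ close to $H$. Cover $J$
by the interiors of finitely many rational boxes. Let $r=2^{-n}$ be so small that $\diam U>2r$, that $n\ge n_0$ for each of these boxes, and that each square $Q(z,7r)$ with
$z\in J$ lies in one of them.

Fix $z\in J$ and consider the annulus $A=\{s:r<|s-z|<7r\}$. A \emph{crosscut} is an arc that joins the two components of $\partial A$ and otherwise lies in $A$. Suppose that
$J$ contains $k\ge2$ disjoint crosscuts. They divide $A$ into $k$ sectors, and the closure of each sector meets exactly two of them.

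On the $j$th crosscut choose $x_j$ with $|x_j-z|=4r$. Then choose $y_j\in U$ with $|y_j-x_j|<r/2$, so close to $x_j$ that it lies in a sector $S_j$ whose closure contains
$x_j$. The set $C_a(y_j,r)$ is crossing, so it contains a point $v_j$ as in \eqref{eq fat}. The connected set $C_a(y_j,r)\cup Q(v_j,r^\lambda)$ lies in $A\setminus L_a$, and
hence in $S_j$. So $S_j$ has area at least $4r^{2\lambda}$. Each sector occurs at most twice among $S_1,\dots,S_k$, and $A$ has area less than $196r^2$. Therefore
\begin{equation}\label{eq cross}
k\le98\,r^{2-2\lambda}.
\end{equation}

We conclude as in \cite{AB99}. For small $r$, the arc $J$ is covered by at most $r^{-\lambda d}$ squares $Q(z,r)$ with $z\in J$. Any subarc of diameter larger than $16r$
contains, away from its endpoints, a crosscut of one of the corresponding annuli. By \eqref{eq cross}, a family of non-overlapping subarcs of diameter larger than $16r$ has at
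most $98\,r^{-\tau}$ members, where $\tau=\lambda d+2\lambda-2$.

Let $\gamma:[0,1]\to J$ be a homeomorphism, and let $m>\tau$. Grouping the increments of $\gamma$ along a partition according to their dyadic size, we see that
\[
\omega(u):=\sup_{0\le u_0<\dots<u_l\le u}\ \sum_{i=1}^l|\gamma(u_i)-\gamma(u_{i-1})|^m\le c\sum_{n\ge0}2^{n(\tau-m)}<\infty .
\]
The $m$-variation $\omega$ of the continuous injective path $\gamma$ is continuous and strictly increasing. It satisfies
$|\gamma(u)-\gamma(u')|^m\le|\omega(u)-\omega(u')|$. Thus $\gamma\circ\omega^{-1}$ is H\"older continuous of order $1/m$. Letting $\lambda\downarrow1$, we can take any $m>d$.

(b). Fix $a$, a rational box $R$, and $\alpha<H$. Cut $R$ into $4^n$ congruent rectangles. For large $n$, a rectangle with center $z$ can meet $L_a$ only if
$|X(z)-a|\le2^{-n\alpha}$. Condition (A2), applied to a constant function, shows that $\Var X(z)$ is bounded below on $R$. So the expected number of centers with this property is
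at most $c\,2^{n(2-\alpha)}$. By Markov's inequality and the Borel--Cantelli lemma, $\overline{\dim}_{\rm B}(L_a\cap R)\le2-\alpha$ a.s. Now let $\alpha\uparrow H$ and apply (a). \qed

\subsection{Proof of Theorem \ref{thm chung}}

Choose $\theta'\in(\beta,\theta)$. Given $r$, let $\rho=2^{-n}$ satisfy $\rho\le r<2\rho$. If $C_a(t,r)$ is crossing, then so is its subset $C_a(t,\rho)$. For small $r$,
Proposition \ref{prop chung} provides a point of this subset at which $X>a+(r/2)^{\theta'}\ge a+r^\theta$. This proves \eqref{eq chung}. Under (A3) we may take $\beta=H$.

Now assume (A3), and let $\theta<\alpha<H$ with $\alpha>0$. Take $t\in\inte R$ and $a=X(t)-r^\alpha$. For small $r$, the oscillation of $X$ on $Q(t,r)$ is less than $r^\alpha$. Then
$C_a(t,r)=Q(t,r)$ is crossing, and $X\le a+2r^\alpha<a+r^\theta$ on it. Hence \eqref{eq chung} fails. \qed

\end{document}
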